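\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}

\title{On the energy and the limit measure of Schatten $p$-harmonic maps between hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study minimizers of the $p$-Schatten energy in a homotopy class of homeomorphisms between closed hyperbolic surfaces. As $p\to\infty$, their energy concentrates on Thurston's maximally stretched lamination, which may carry many transverse measures. We show that the size of the energy and the choice of the measure are governed by an entropy maximization problem on a train track of width about $p^{-1/2}$. If the lamination has finitely many leaves, the normalized energy densities converge, and we compute their limit. In general they do not converge, and every closed oriented hyperbolic surface is the domain of a counterexample. This settles the uniqueness problem for the limit measure of Daskalopoulos and Uhlenbeck.
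\end{abstract}

\section{Introduction}

Given two closed oriented hyperbolic surfaces $M$, $N$ and a homeomorphism $M\to N$ that is not homotopic to an isometry, we minimize in its homotopy class the functional
\begin{equation}\label{Jp}
J_p(f)=\int_M\bigl(s_1(df)^p+s_2(df)^p\bigr)\,dA .
\end{equation}
Here $s_1\ge s_2$ are the singular values and $p>2$ is a large parameter. We denote by $u_p$ a minimizer among maps of class $W^{1,p}$, and set
\[
E_p=J_p(u_p),\qquad \mu_p=E_p^{-1}\bigl(s_1(du_p)^p+s_2(du_p)^p\bigr)\,dA .
\]
Our aim is to describe the numbers $E_p$ and the probability measures $\mu_p$ as $p\to\infty$.

The limit problem goes back to Thurston \cite{Th}. He proved that the least Lipschitz constant $L$ in the homotopy class is greater than one and equals the supremum of the ratios of lengths of closed geodesics in $N$ and in $M$. He also found a canonical geodesic lamination $\lambda\subset M$ along which the stretch $L$ is attained. Gu\'eritaud and Kassel \cite{GK} extended this theory and identified $\lambda$ with the common stretch locus of all best Lipschitz maps.

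Thurston expected a duality between Lipschitz maps and measures to lie behind these results. Such a duality was constructed by Daskalopoulos and Uhlenbeck, first for maps to the circle \cite{DU1} and then for maps between surfaces \cite{DU2}. The functional \eqref{Jp} is theirs; the approximation by $\int s_1^p$ had been suggested in \cite{SS}. It is proved in \cite{DU2} that $u_p$ exists, that $u_p$ converges along subsequences to best Lipschitz maps, and that every weak limit of $\mu_p$ (denoted there by $|S|$) is supported in $\lambda$. The sequel \cite{DU3} relates these limits to transverse measures on $\lambda$ and to earthquakes.

Every transverse measure on $\lambda$ realizes the length ratio $L$, so the limit problem cannot tell which of them is produced by the approximation. Uniqueness is listed among the open problems in \cite{DU2}, where a positive answer is announced for laminations consisting of closed geodesics. For maps to the circle, \cite[Conjecture 9.3]{DU1} predicts a unique and equally distributed limit. As for $E_p$, we know of no asymptotics in the literature that go beyond $E_p^{1/p}\to L$.

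Here we resolve the question for the measures $\mu_p$; uniqueness of the limit map is not discussed. The mechanism is as follows. At distance $d$ from a leaf one can gain the factor $\cosh d$ in the Lipschitz constant. The energy therefore lives in Gaussian tubes of width $p^{-1/2}$. At this scale $\lambda$ looks like a train track, whose length is of order $\log p$ unless all leaves are closed. By sliding the map along the track one redistributes the energy among the branches, and the best distribution maximizes an entropy. For finitely many leaves this problem has a limit. For infinitely many leaves the track keeps splitting, and the distribution may oscillate on the scale $\log\log p$.

Several ingredients have a history. Selection by a local Gaussian analysis is familiar from the vanishing viscosity limit in weak KAM theory \cite{AIPS}, and \eqref{Jp} is a relative of the exponential approximation of Evans \cite{Ev}. Our lower bound uses the duality between $L^p$ norms and families of curves \cite{Fu}. The upper bound starts from the nearest point projection to $\lambda$, as do the constructions in \cite{CF,FLM}, and relies on the extension theorem of \cite{GK}. The finite dimensional problem that we arrive at is a form of matrix balancing \cite{Os}.

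\section{Main results}

Maps are identified with their equivariant lifts to the hyperbolic plane. The letter $C$ denotes positive constants depending only on $M$, $N$ and the homotopy class. We say that a map \emph{stretches} a lamination if it sends every leaf onto a geodesic, multiplying arc length by $L$. The following known results are used throughout.

\medskip\noindent
(A) (\cite[Theorem 8.2]{Th}, \cite[Theorem 1.3 and Section 9]{GK}) The lamination $\lambda$ is nonempty and chain recurrent, and it is stretched by every $L$-Lipschitz map in the class. It contains every chain recurrent lamination that is stretched by some $L$-Lipschitz homeomorphism in the class. There is an $L$-Lipschitz map $f_0$ in the class whose local Lipschitz constant is less than $L$ at each point of $M\setminus\lambda$.

\medskip\noindent
(B) (\cite[Theorem 1.6]{GK}) An equivariant $L$-Lipschitz map defined on a nonempty closed invariant subset of the hyperbolic plane has an equivariant $L$-Lipschitz extension to the whole plane.

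\medskip
We next recall the train tracks associated with $\lambda$, see \cite{Th,Bo,PH}. The set $\lambda$ has zero area. The metric completion $\Omega$ of $M\setminus\lambda$ is a surface with geodesic boundary. It consists of a compact part and $n\ge0$ \emph{spikes}, each isometric to a region
\begin{equation}\label{spike}
\{x+iy;\ 0\le x\le1,\ y\ge y_0\}
\end{equation}
of the upper half-plane. One has $n=0$ exactly when all leaves are closed. We call $\log y$ the \emph{depth} in a spike.

For large $t$, let $P_t$ be the union of $\lambda$ and the parts of the spikes of depth at least $t$. The horocyclic arcs $y=\mathrm{const}$ extend across $\lambda$ to a Lipschitz foliation of $P_t$. It is orthogonal to $\lambda$, and its holonomy preserves arc length on the leaves of $\lambda$. Its leaves are called \emph{ties}. A spike crosses a short transversal at depths separated by a fixed amount, so every tie is a point or an arc of length at most $Ce^{-t}$.

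Collapsing each tie to a point, we obtain a metric graph $\tau_t$. Its vertices are the ties that contain one of the $n$ horocyclic arcs of depth $t$. An isolated closed leaf is regarded as one edge with an auxiliary vertex. The number of edges is at most $C$, and the length of an edge $e$ is denoted by $\ell_e$. At each vertex the edges arrive from two sides. A \emph{weight} is a collection of numbers $\phi_e\ge0$ whose sums over the two sides of each vertex are equal. Set
\begin{equation}\label{Z}
Z(t)=\max\Bigl\{\sum_e\ell_e\,\phi_e(1-\log\phi_e);\ \phi\ \text{is a weight on }\tau_t\Bigr\}.
\end{equation}
By Lemma \ref{graph} below, the maximizer $\phi$ is unique and $Z(t)=\sum\ell_e\phi_e$. Choose over each edge $e$ a leaf segment that projects isometrically onto it, and let $ds_e$ be arc length on this segment. Then
\[
\nu_t=Z(t)^{-1}\sum_e\phi_e\,ds_e
\]
is a probability measure on $\lambda$. The choice of the segments has no effect on weak limits as $t\to\infty$.

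Finally, we put
\[
w_p=\sqrt{2\pi/p},\qquad t_p^\pm=\tfrac12\log p\pm\log\log p ,
\]
and call a sequence $p\to\infty$ \emph{regular} if $Z(t_p^-)/Z(t_p^+)\to1$ along it.

\begin{thm}\label{th1}
As $p\to\infty$,
\begin{equation}\label{main}
(1-o(1))\,Z(t_p^+)\le\frac{E_p}{L^pw_p}\le(1+o(1))\,Z(t_p^-).
\end{equation}
Moreover, the following statements hold.

\medskip\noindent
(i) Along every regular sequence,
\[
E_p\sim L^pw_p\,Z(\tfrac12\log p)\qquad\text{and}\qquad \mu_p-\nu_{t_p^+}\to0\ \text{ weakly}.
\]

\noindent
(ii) There is a set $\mathcal E\subset(0,\infty)$ of density zero such that every sequence $p\to\infty$ with $\log p\notin\mathcal E$ is regular.

\medskip\noindent
(iii) If $n>0$, then for all large $p$ the ratio of $E_p$ to $L^pp^{-1/2}\log p$ lies between two positive constants. Every weak limit of $\mu_p$ gives positive mass to each component of $\lambda$ that is not a closed geodesic.
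\end{thm}

When $\lambda$ has finitely many leaves, the exceptional set is not needed and the answer is explicit. Let $l_1,\dots,l_m$ be the non-closed leaves. Each of their $2m$ ends spirals onto a closed leaf. We call $x\in[0,\infty)^m$ \emph{balanced} if, for every closed leaf $\gamma$, the sum of the $x_i$ over the ends approaching $\gamma$ from the left equals the sum over the ends approaching it from the right. This common value is denoted by $\Phi_\gamma(x)$. Let $\bar x$ be the balanced vector that maximizes $\sum x_i(1-\log x_i)$, and let $Z_0$ be the maximum. Varying $\bar x$ along its ray shows that $Z_0=\sum\bar x_i$.

\begin{thm}\label{th2}
Assume that $\lambda$ has finitely many leaves. Then $\mu_p$ converges as $p\to\infty$.

\medskip\noindent
(i) If all leaves are closed, then $E_p\sim L^pw_p\,\mathrm{length}(\lambda)$, and the limit is normalized arc length on $\lambda$.

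\medskip\noindent
(ii) Otherwise $E_p\sim Z_0L^pw_p\log p$, and
\[
\mu_p\to\sum_\gamma\frac{\Phi_\gamma(\bar x)}{Z_0}\,\frac{ds_\gamma}{\mathrm{length}(\gamma)} ,
\]
where the sum runs over the closed leaves and $ds_\gamma$ is arc length on $\gamma$.
\end{thm}

In case (ii) the masses of the closed leaves depend only on the pattern of the spiralling leaves, although the latter carry no transverse measure. An isolated closed leaf receives no mass at all. If every closed leaf has equally many ends on its two sides, then $\bar x=(1,\dots,1)$ and the masses are proportional to the numbers of ends.

The last result shows that convergence fails in general.

\begin{thm}\label{th3}
For every closed oriented hyperbolic surface $M$ and every $L>1$ there are a hyperbolic surface $N$ and a homotopy class of homeomorphisms $M\to N$, with least Lipschitz constant $L$, such that $\mu_p$ has no weak limit as $p\to\infty$. The numbers $E_p/(L^pw_p\log p)$ have no limit either.
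\end{thm}

\begin{rem}
The proofs do not use the Euler--Lagrange equation. They apply to all maps $f_p$ in the class with $J_p(f_p)\sim E_p$, and to the functional $\int s_1^p$. They also apply if $p$ is restricted to even integers. For sequences that are not regular we obtain only \eqref{main} and Theorem \ref{th1}(iii).
\end{rem}

\section{The entropy problem on a train track}\label{s3}

Let $\partial_t$ be what remains of $\partial\Omega$ after the points of depth greater than $t$ are removed. It consists of the ends of the ties, and it covers the interior of each edge of $\tau_t$ twice, isometrically. Hence
\begin{equation}\label{length}
\mathrm{length}(\tau_t)=\tfrac12\,\mathrm{length}(\partial_t)=nt+\mathrm{const}.
\end{equation}

A \emph{train path} is a path in $\tau_t$ that passes from one side to the other at each vertex. If $c$ is a closed train path, the numbers $m_e(c)$ of its passages through the edges form a weight $m(c)$. Since $\lambda$ is chain recurrent, every edge lies on a closed train path.

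Let $\vec\tau_t$ be the double cover of $\tau_t$ obtained by choosing a direction transverse to the tie. It is a directed graph. Weights lift to circulations on it, and its directed cycles project to closed train paths. We call a function on $\vec\tau_t$ \emph{odd} if it changes sign when the direction is reversed. The derivative $\chi'$ of an odd function $\chi$, taken in the chosen direction, is a function on $\tau_t$.

\begin{lem}\label{graph}
For large $t$ the following holds.

\medskip\noindent
(i) Problem \eqref{Z} has a unique maximizer $\phi$. It satisfies $0<\phi_e\le C$ and $Z(t)=\sum\ell_e\phi_e$. Moreover, $\phi=\sum_ja_j\,m(c_j)$ with at most $C$ terms, where $0<a_j\le1$ and $m_e(c_j)\le2$.

\medskip\noindent
(ii) There is a continuous odd function $\chi$ on $\vec\tau_t$ such that $\chi'=\log\phi_e$ on each edge $e$ and $|\chi|\le Ct$.

\medskip\noindent
(iii) $Z(t')\le Z(t)+Cn(t'-t)$ for $t'\ge t$.

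\medskip\noindent
(iv) $Z(t)$ is a sum over the components of $\lambda$. A component that is a closed geodesic contributes its length, and $\phi=1$ on it. Any other component contributes between $t/C$ and $Ct$.
\end{lem}

\begin{proof}
The functional in \eqref{Z} is strictly concave and tends to $-\infty$ at infinity, so the maximizer exists and is unique. Its derivative in $\phi_e$ is $+\infty$ at $\phi_e=0$, and $e$ lies on a closed train path. Hence $\phi_e>0$. Varying $\phi$ in the direction $m(c)$, we obtain
\begin{equation}\label{cycle}
\sum_em_e(c)\,\ell_e\log\phi_e=0\qquad\text{for every closed train path }c .
\end{equation}
Write the lift of $\phi$ as a sum of at most $C$ simple directed cycles $c_j$ with coefficients $2a_j>0$. Then $\phi=\sum a_jm(c_j)$ and $m_e(c_j)\le2$. If $2a_j>1$, then $\log\phi_e>0$ along $c_j$, contrary to \eqref{cycle}. This gives the bounds in (i). It also follows from \eqref{cycle} that $\sum\ell_e\phi_e\log\phi_e=0$, which gives the formula for $Z(t)$.

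Each edge of $\vec\tau_t$ lies on a directed cycle, so the components of $\vec\tau_t$ are strongly connected. By \eqref{cycle}, $\log\phi$ has a primitive $\chi$ on each of them, which we make vanish at some point. Any two points of a component are joined in both directions by directed paths of length at most $Ct$, and $\chi'\le C$. Therefore $|\chi|\le Ct$. Replacing $\chi$ by its odd part does not change $\chi'$, and (ii) follows.

To prove (iii), pull $\chi$ back by the natural map $\vec\tau_{t'}\to\vec\tau_t$, and let $\tilde\phi$ be the maximizer on $\tau_{t'}$. We have $\int_{\tau_{t'}}\tilde\phi\,\chi'=0$ because $\tilde\phi$ lifts to a circulation. The inequality $\tilde\phi(1-\log\tilde\phi)\le e^{\chi'}-\tilde\phi\chi'$ then yields
\[
Z(t')\le\int_{\tau_{t'}}e^{\chi'}=\frac12\int_{\partial_{t'}}e^{\chi'}\le Z(t)+Cn(t'-t).
\]

The components of $\tau_t$ correspond to those of $\lambda$, and \eqref{Z} splits accordingly. Since $\phi(1-\log\phi)\le1$ with equality at $\phi=1$, each component contributes at most its length, with equality for a circle. A component with spikes has an edge of length at least $t/C$. This edge lies on a closed train path $c$ with $m(c)\le2$, and the weight $m(c)/2$ gives the lower bound in (iv).
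\end{proof}

\section{Lower bound for the energy via Gaussian tubes}

In this section we estimate the energy of an arbitrary map from below. We test it on curves parallel to the closed geodesics that follow the paths $c_j$ of Lemma \ref{graph}. The weight $e^\psi$ in the next statement will serve later to identify the measure.

\begin{prop}\label{lower}
Let $\psi\in C(M)$, and let $f_p\in W^{1,p}$ be any maps in the homotopy class. Then, as $p\to\infty$,
\begin{equation}\label{lowerb}
\int_Me^\psi s_1(df_p)^p\,dA\ge L^pw_p\,Z(t_p^+)\Bigl(1+\int\psi\,d\nu_{t_p^+}-o(1)\Bigr).
\end{equation}
\end{prop}

\begin{proof}
Set $t=t_p^+$, $Z=Z(t)$, $X=s_1(df_p)/L$ and
\[
\delta=e^{-t}=\frac1{\sqrt p\,\log p}.
\]
Let $\phi=\sum a_jm(c_j)$ be the maximizer on $\tau_t$. Lemma \ref{closed} in Appendix \ref{app} provides closed geodesics $\gamma_j$ that follow $c_j$ within distance $C\delta$. Their lengths $\ell_j$ differ from those of $c_j$ by $O(\delta)$, so that $\sum a_j\ell_j=Z+o(1)$. Every closed curve in $N$ homotopic to $f_p(\gamma_j)$ has length at least $L(1-C\delta^2)\ell_j$.

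\medskip\noindent
{\bf Step 1. The test density.} Fix $R>1$. Let $\iota_j(s,v)$ be the point at signed distance $v$ from $\gamma_j(s)$ along the normal, where $s\in\mathbb R/\ell_j\mathbb Z$ and $|v|\le R/\sqrt p$. The area element in these coordinates is $\cosh v\,ds\,dv$. Put
\[
G(v)=e^{-pv^2/2},\qquad \rho(z)=\sum_ja_j\sum_{\iota_j(s,v)=z}G(v).
\]
All integrals in $v$ below are taken over $|v|\le R/\sqrt p$. Two preimages of a point under $\iota_j$ have $s$-coordinates at least $1/C$ apart. Hence $\rho\le C\log p$. The support of $\rho$ has area at most $CRw_pZ$.

By Young's inequality,
\[
e^\psi X^p\ge p\rho X-(p-1)\rho\exp\frac{\log\rho-\psi}{p-1}.
\]
Since $e^a\le1+a+a^2$ for $a\le1$, we obtain for large $p$
\begin{equation}\label{young}
e^\psi X^p\ge p\rho(X-1)+\rho(1-\log\rho+\psi)-\frac{\rho(\log\rho-\psi)^2}{p-1}.
\end{equation}
The integral of the last term is $o(w_pZ)$.

For almost every $v$ the map $f_p$ is absolutely continuous on the closed curve $\iota_j(\cdot,v)$. Therefore $\int X(\iota_j(s,v))\cosh v\,ds\ge(1-C\delta^2)\ell_j$. As $p\delta^2\to0$, it follows that
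\begin{equation}\label{first}
\begin{split}
p\int_M\rho(X-1)\,dA&\ge\sum_ja_j\ell_j\int G(v)\,p\,(1-C\delta^2-\cosh v)\,dv\\
&=-Z\int\frac{pv^2}2\,G(v)\,dv+o(w_pZ).
\end{split}
\end{equation}

\medskip\noindent
{\bf Step 2. Away from the vertices the tubes do not overlap.} Call a point of $\tau_t$ \emph{good} if every tie within distance $1$ of it has both ends in $\partial_{t_p^-}$ and contains no horocyclic arc of depth $t$. The set $\partial_t\setminus\partial_{t_p^-}$ consists of $2n$ intervals of length $2\log\log p$. So the points that are not good have total length at most $Cn\log\log p$.

Suppose that $\gamma_j(s)$ corresponds to a good point of an edge $e$, and let $z=\iota_j(s,v)$. The part of $P_t$ lying over the unit neighbourhood of this point is a rectangle of width at most $C\delta$. On both sides it is bordered by collars, free of points of $P_t$, of width at least
\[
e^{-t_p^-}/C=\frac{\log p}{C\sqrt p}.
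\]
For large $p$, the ball of radius $3R/\sqrt p$ about $z$ thus meets $P_t$ only in this rectangle.

Consequently, every solution of $\iota_i(s',v')=z$ comes from a passage of $c_i$ through $e$, and each passage gives at most one solution. Along such a passage $\gamma_i$ is within $C\delta$ of $\gamma_j$, whence $|v'|\ge|v|-C\delta$. Since $\sum_ia_im_e(c_i)=\phi_e$ and $\sqrt p\,\delta\to0$, we conclude that
\begin{equation}\label{good}
\log\rho(\iota_j(s,v))\le\log\phi_e-\frac{pv^2}2+o(1),
\end{equation}
uniformly over good points.

\medskip\noindent
{\bf Step 3. Summation.} We have
\[
\int_M\rho(1-\log\rho+\psi)\,dA=\sum_ja_j\iint G(v)\,(1-\log\rho+\psi)(\iota_j(s,v))\cosh v\,ds\,dv .
\]
At good points we use \eqref{good}. At the other points we use $\log\rho\le C\log\log p$. There the quantity $a_j(|\log\phi_e|+pv^2/2)$ is at most $CR^2$, because $a_j\le\phi_e\le C$. Extending \eqref{good} to all points therefore introduces an error $O(nw_p(\log\log p)^2)$, which is $o(w_pZ)$ by Lemma \ref{graph}(iv). By \eqref{Z} and the continuity of $\psi$,
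\[
\int_M\rho(1-\log\rho+\psi)\,dA\ge Z\int G(v)\Bigl(1+\int\psi\,d\nu_t+\frac{pv^2}2\Bigr)dv-o(w_pZ).
\]
When this is added to \eqref{first}, the terms with $pv^2/2$ cancel. The ratio $w_p^{-1}\int G\,dv$ does not depend on $p$ and tends to $1$ as $R\to\infty$. Hence \eqref{young} implies \eqref{lowerb}.
\end{proof}

\section{Upper bound for the energy and selection of the measure}

We now construct maps whose energy matches the lower bound. The starting point is $f_0$ composed with the nearest point projection to $\lambda$. This map is made continuous in the spikes, extended to $M$, and then slid along the leaves by means of the function $\chi$ of Lemma \ref{graph}.

Write $d(z)=\dist(z,\lambda)$ and $U_r=\{d\le r\}$. We fix $\theta\in(0,1/4)$, which will tend to zero at the end.

\subsection*{A model map near the lamination}

Consider a spike \eqref{spike}. The images of its two sides under $f_0$ are geodesics traversed with speed $L$, and the distance between $f_0(iy)$ and $f_0(1+iy)$ tends to zero. In suitable half-plane coordinates on the target we therefore have
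\[
f_0(iy)=iy^L,\qquad f_0(1+iy)=\kappa+iy^L
\]
with a real constant $\kappa$. We call $\{1/3\le x\le2/3\}$ the \emph{middle} of the spike. There $d$ is comparable with $1/y$.

Let $r_0$ be small. Each point $z\in U_{r_0}\setminus\lambda$ outside the middles has a unique nearest point $\gamma(\sigma(z))$ on $\partial\Omega$, where $\gamma$ is a boundary leaf with an arc length parameter. In a spike we take the depth as this parameter, so that
\[
\sigma=\tfrac12\log\bigl(y^2+\min(x,1-x)^2\bigr),
\]
and we use the same formula in the middle. Almost everywhere $|\nabla\sigma|=\sech d$. If $e_x$ denotes the horizontal unit vector in a spike, then $|\nabla\sigma\cdot e_x|\le Cd$.

Fix a smooth function $\eta:[0,1]\to[0,1]$ equal to $0$ on $[0,1/3]$ and to $1$ on $[2/3,1]$. For a \emph{displacement} $\xi$ on $U_{r_0}\setminus\lambda$, that is, a function which changes sign together with the orientation of $\gamma$, we define
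\begin{equation}\label{Fxi}
F^\xi=\begin{cases}f_0(\gamma(\sigma+\xi))&\text{outside the middles},\\ \kappa\eta(x)+i\,e^{L(\sigma+\xi)}&\text{in the middles}.\end{cases}
\end{equation}
The two formulas agree for $x=1/3$ and $x=2/3$.

In orthonormal frames the rows of $dF^\xi$ are $A=L\nabla(\sigma+\xi)$ and $B$, where $B=0$ outside the middles and $B=\kappa\eta'(x)\,y\,e^{-L(\sigma+\xi)}e_x$ in them. If $|\xi|\le1$, then
\[
|B|\le Cy^{1-L}\le Cr_0^{L-1}.
\]
For $|A|>|B|$ one has $s_1^2\le|A|^2+(A\cdot B)^2/(|A|^2-|B|^2)$, and always $s_2\le|B|$. Suppose that $|A|\ge L/2$ and, in the middles, $|A\cdot e_x|\le Cd$. Since $L>1$, we can choose $r_0=r_0(\theta)$ so small that then, on $U_{r_0}$,
\begin{equation}\label{sv}
s_1(dF^\xi)\le|A|+\frac{L\theta}4d^2,\qquad s_2(dF^\xi)\le\frac L4,\qquad \sech d\le1-\Bigl(\frac12-\frac\theta4\Bigr)d^2 .
\end{equation}

Let $F$ be equal to $F^0$ off $\lambda$ and to $f_0$ on $\lambda$. Then $\dist(F,f_0)\le Cd$, so $F$ is continuous. It is Lipschitz on $\lambda$ and has bounded differential off $\lambda$, hence it is locally Lipschitz. Since $\lambda$ has zero area, \eqref{sv} shows that its local Lipschitz constant is at most $L$.

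\begin{lem}\label{extension}
There are $r\in(0,r_0/2)$ and an $L$-Lipschitz map $f_1$ in the homotopy class such that $f_1=F$ on $U_r$.
\end{lem}

\begin{proof}
By (B), it suffices to show that $F$ is $L$-Lipschitz on the lift of $U_r$. Take two points $z,z'$ of this lift. If the segment $[z,z']$ lies in the interior of the lift of $U_{r_0}$, the local bound applies.

Otherwise $[z,z']$ contains a subsegment of length $r_0/2$ on which $d\ge r_0/2$. The local Lipschitz constant of $f_0$ is upper semicontinuous, so it is at most $L-\varepsilon$ on $\{d\ge r_0/2\}$ for some $\varepsilon>0$. Hence
\[
\dist(F(z),F(z'))\le L\dist(z,z')-\varepsilon r_0/2+Cr ,
\]
which is at most $L\dist(z,z')$ for small $r$.
\end{proof}

\subsection*{Sliding along the track}

\begin{prop}\label{upper}
As $p\to\infty$, we have $E_p\le(1+o(1))L^pw_pZ(t_p^-)$.
\end{prop}

\begin{proof}
Set $t=t_p^-$, and let $\chi$ be given by Lemma \ref{graph}(ii). We regard $\chi$ as an odd function on the oriented leaves of $\lambda$, constant on ties. Very short edges may make $\chi'$ very negative. We therefore pass to the average along the leaves,
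\[
\chi_*(\gamma(s))=\int_{-1/2}^{1/2}\chi(\gamma(s+s'))\,ds' .
\]
This function is Lipschitz on $\lambda$ for each $p$, and
\begin{equation}\label{chistar}
|\chi_*|\le C\log p,\qquad -C\log p\le\chi_*'\le C .
\end{equation}
It takes equal values on the two sides of a spike at every depth greater than $t+1$. By Jensen's inequality,
\begin{equation}\label{jensen}
\int_{\partial_{t+1}}e^{\chi_*'}\,ds\le\int_{\partial_{t+2}}e^{\chi'}\,ds\le2Z(t)+Cn .
\end{equation}

Put $\xi_0=\chi_*/((1-\theta)p)$. Define the displacement by $\xi=\xi_0(\gamma(\sigma))$ outside the middles, and by
\[
\xi=(1-\eta(x))\,\xi_0(ie^\sigma)+\eta(x)\,\xi_0(1+ie^\sigma)
\]
in them. Let $\zeta$ be a smooth cut-off function of $d$, equal to $1$ on $U_{r/2}$ and to $0$ outside $U_r$. We define a map $g$ by
\[
g=F^{\zeta\xi}\ \text{ on }U_r\setminus\lambda,\qquad g=f_1\ \text{ outside }U_r,\qquad g(\gamma(s))=f_0\bigl(\gamma(s+\xi_0(\gamma(s)))\bigr)\ \text{ on }\lambda .
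\]
It is equivariant and continuous. It is Lipschitz on $\lambda$ and has bounded differential off $\lambda$, so it is Lipschitz.

Our competitor is the map $g_p$ for which $g_p(z)$ divides the segment from $g(z)$ to $f_0(z)$ in the ratio $\theta:(1-\theta)$. By the convexity of the distance in the hyperbolic plane,
\begin{equation}\label{convex}
|dg_p(V)|\le(1-\theta)|dg(V)|+\theta|df_0(V)|
\end{equation}
almost everywhere, for all tangent vectors $V$.

Outside $U_{r/2}$ we have $s_1(dg)\le L+O(\log p/p)$ by \eqref{chistar}, while $s_1(df_0)$ is bounded away from $L$. In $U_{r/2}$ the bounds \eqref{sv} and \eqref{convex} give $s_2(dg_p)\le L/2$. So both $J_p(g_p)$ outside $U_{r/2}$ and the integral of $s_2^p$ over $U_{r/2}$ are exponentially small compared with $L^p$. It remains to estimate $s_1(dg_p)$ in $U_{r/2}$.

Let $a$ denote $\chi_*'(\gamma(\sigma))$ outside the middles, and the corresponding convex combination of the two boundary values in the middles. Then
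\[
\nabla(\sigma+\xi)=\Bigl(1+\frac a{(1-\theta)p}\Bigr)\nabla\sigma+b\,e_x ,
\]
where $b$ vanishes except in the parts of the middles with $\sigma\le t+1$. In those parts $y\le e^{t+1}=e\sqrt p/\log p$ and $1/y\le Cd$, so that
\[
|b|\le C\,\frac{y\log p}p\le\frac{Cd}{\log p}.
\]
The term $be_x$ thus changes $|\nabla(\sigma+\xi)|$ by $o(1)d^2$. From \eqref{sv} and \eqref{chistar} we get, for large $p$,
\[
\frac{s_1(dg)}L\le1+\frac a{(1-\theta)p}-\frac{1-2\theta}2\,d^2 .
\]
Together with \eqref{convex} this gives
\begin{equation}\label{gauss}
s_1(dg_p)^p\le L^p\exp\Bigl(a-\frac{1-3\theta}2\,pd^2\Bigr)\qquad\text{in }U_{r/2}.
\end{equation}

We integrate \eqref{gauss} over three regions.

The first consists of the points outside the middles whose nearest point lies in $\partial_{t+1}$. Here the area element is $\cosh d$ times the product of arc length on $\partial\Omega$ and on the normal. By \eqref{jensen}, the integral is at most
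\[
L^pw_p(1-3\theta)^{-1/2}(1+o(1))\,(Z(t)+Cn).
\]

The second consists of the parts of the middles with $\sigma\le t+1$. Here $pd^2\ge(\log p)^2/C$ and $a\le C$, so the integral is $o(L^pw_p)$.

The third consists of the parts of the spikes with $\sigma>t+1$. Here $a\le C$ and the level $\sigma$ has width at most $Ce^{-\sigma}$. With a constant that may depend on $\theta$, the integral is at most
\[
CnL^p\int_t^\infty\min(w_p,e^{-\sigma})\,d\sigma\le CnL^pw_p\log\log p .
\]

By Lemma \ref{graph}(iv), $n\log\log p=o(Z(t))$. Hence
\[
\limsup_{p\to\infty}\frac{E_p}{L^pw_pZ(t_p^-)}\le(1-3\theta)^{-1/2},
\]
and we let $\theta\to0$.
\end{proof}

\subsection*{Proof of Theorem \ref{th1}}

Proposition \ref{lower} with $\psi=0$ and Proposition \ref{upper} give \eqref{main}.

Consider a regular sequence. By Lemma \ref{graph}(iii),
\[
Z(t_p^+)-Cn\log\log p\le Z(\tfrac12\log p)\le Z(t_p^-)+Cn\log\log p .
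\]
So the three values of $Z$ are asymptotically equal, which proves the formula for $E_p$. Now apply Proposition \ref{lower} to $u_p$ with $h\psi$ in place of $\psi$, where $0<|h|\le1$. Dividing by $E_p$, we obtain
\[
\int e^{h\psi}\,d\mu_p\ge1+h\int\psi\,d\nu_{t_p^+}-o(1).
\]
Since $e^{h\psi}=1+h\psi+O(h^2)$ and $h$ may have either sign,
\[
\limsup\Bigl|\int\psi\,d\mu_p-\int\psi\,d\nu_{t_p^+}\Bigr|=O(|h|).
\]
Letting $h\to0$ completes the proof of (i).

If $n=0$, then $Z$ is constant and (ii) is trivial. Let $n>0$. By Lemma \ref{graph}, the function $Y(t)=Ct-Z(t)$ is nondecreasing for a suitable $C$, and $Y(t)=O(t)$. For large $T$ and $H=\log4T$ it follows that
\[
\int_T^{2T}\bigl(Y(t+H)-Y(t-H)\bigr)\,dt\le CTH .
\]
The set of $t\in[T,2T]$ at which the integrand exceeds $\sqrt T$ has measure at most $C\sqrt T\log T$. If $t=\frac12\log p$ belongs to $[T,2T]$ and not to this set, then $Z(t_p^+)-Z(t_p^-)=O(\sqrt T)$, whereas $Z(t_p^+)\ge T/C$. Taking the union of these sets over dyadic $T$ and multiplying it by $2$, we obtain $\mathcal E$. This proves (ii).

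The bounds for $E_p$ in (iii) follow from \eqref{main} and Lemma \ref{graph}(iv). Let $\lambda'$ be a component that is not a closed geodesic, and let $\mu$ be a weak limit of $\mu_p$. We know that $\nu_t(\lambda')\ge1/C$ and $E_p\le CL^pw_pZ(t_p^+)$. Apply Proposition \ref{lower} with $0\le\psi\le K$, where $\psi=K$ on $\lambda'$ and $\psi$ is supported near $\lambda'$. Shrinking the support, we get
\[
C\bigl(1+e^K\mu(\lambda')\bigr)\ge1+K/C .
\]
For large $K$ this forces $\mu(\lambda')>0$. Theorem \ref{th1} is proved. \hfill$\square$

\section{Laminations with finitely many leaves}\label{s6}

Here we prove Theorem \ref{th2}. If all leaves are closed, then $\tau_t=\lambda$ and $\phi\equiv1$, so (i) is contained in Theorem \ref{th1}.

Assume that $m\ge1$. The ends approaching a closed leaf $\gamma$ from one side all spiral in the same direction. A closed train path that follows such an end towards $\gamma$ has to leave along an end spiralling in the opposite direction. By chain recurrence, a closed leaf that is not isolated is therefore approached from both sides, in opposite directions.

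Each end is adjacent to a spike on both of its sides, and each spike has two sides. Hence $n=2m$. Along an end, the depth in the adjacent spikes equals arc length up to an additive constant. So $l_i$ contains a segment of length $2t+O(1)$, with both ends at depth $t+O(1)$, whose ties are single points. It gives a \emph{long} edge of $\tau_t$ of length $2t+O(1)$. By \eqref{length}, the other edges have total length $O(1)$. They lie in thin annuli about the closed leaves.

A train path that enters the annulus about $\gamma$ along a long edge from one side can leave it only along a long edge on the other side. It can leave along any of these edges after running a bounded distance along $\gamma$. Thus the values of a weight on the long edges form a balanced vector. Conversely, every balanced vector $x$ extends to a weight bounded by $C\max x_i$. The maximizing weights are bounded by Lemma \ref{graph}(i), and we conclude that
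\begin{equation}\label{finite}
Z(t)=2tZ_0+O(1).
\end{equation}
By strict concavity, the maximizing weights of the long edges converge to $\bar x$.

It follows from \eqref{finite} that every sequence $p\to\infty$ is regular and that $E_p\sim Z_0L^pw_p\log p$. Each half of the $i$-th long edge has $\nu_t$-mass $\bar x_i/(2Z_0)+o(1)$, and it equidistributes on the closed leaf onto which it spirals. Summing over the ends on both sides of $\gamma$, we obtain the mass $\Phi_\gamma(\bar x)/Z_0$. An application of Theorem \ref{th1}(i) completes the proof. \hfill$\square$

\section{Example}

In this section we prove Theorem \ref{th3}. The lamination will have two competing components, one with a stable track and one whose track keeps splitting.

\subsection*{The pair of surfaces}

Choose in $M$ two one-holed tori $T_1,T_2$ with geodesic boundaries and disjoint interiors. Let $\Gamma$ be a union of disjoint oriented closed geodesics that contains $\partial T_1\cup\partial T_2$ and cuts the rest of $M$, if there is any, into pairs of pants. We take the following laminations.
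\begin{itemize}
\item $\lambda_1$ is any minimal lamination without closed leaves in the interior of $T_1$.
\item $\lambda_2$ consists of a closed geodesic in the interior of $T_2$ and one leaf whose ends spiral onto it from the two sides in opposite directions.
\end{itemize}
Both are chain recurrent, and $T_i\setminus\lambda_i$ is an annulus with two spikes.

Add a leaf running from each of these spikes to $\partial T_i$, and three leaves in each pair of pants, so as to obtain a maximal lamination $\Lambda$. We let all the ends that spiral onto $\Gamma$ do so in the direction of its orientation. Then, by the observation at the beginning of Section \ref{s6}, none of the added leaves belongs to a chain recurrent sublamination of $\Lambda$.

Thurston's stretch construction \cite[Corollary 4.2]{Th} yields a hyperbolic surface $N$ and an $L$-Lipschitz homeomorphism $M\to N$ that stretches $\Lambda$. The lengths of the curves in $\Gamma$ are multiplied by $L$, so $L$ is the least Lipschitz constant. Two geodesics stretched by the same $L$-Lipschitz map cannot cross when $L>1$ \cite[Section 5]{GK}. As $\Lambda$ is maximal, $\lambda\subset\Lambda$. Now (A) shows that
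\[
\lambda=\lambda_1\cup\lambda_2\cup\Gamma .
\]
Let $Z_i(t)$ be the contribution of $\lambda_i$ to $Z(t)$. By \eqref{finite}, applied to $\lambda_2$, and Lemma \ref{graph},
\begin{equation}\label{masses}
Z_2(t)=2t+O(1),\qquad Z(t)=Z_1(t)+2t+O(1),\qquad \nu_t(\lambda_1)=\frac{Z_1(t)}{Z(t)} .
\end{equation}

\subsection*{The track of $\lambda_1$}

The lamination $\lambda_1$ is orientable, with one spike pointing forward and one backward. Its track has total length $\mathcal L(t)=2t+O(1)$. Except at isolated \emph{splitting times}, it has two vertices, one where two edges merge and one where two edges separate. Since every edge lies on a cycle, one edge, called \emph{large}, goes from the first vertex to the second, and two \emph{small} edges go back. The weight of the large edge is the sum of the weights of the small ones.

As $t$ grows, both vertices move into the large edge with unit speed. At a splitting time this edge has shrunk to a point, and the track consists of two loops. Then the vertices pass each other and a new small edge appears between them. One of the loops becomes the large edge and the other becomes a small edge. If their lengths are $\alpha$ and $\beta$ respectively, then at time $s$ after the splitting the three lengths are
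\begin{equation}\label{three}
\alpha-2s,\qquad 2s,\qquad \beta+2s .
\end{equation}
The next splitting occurs at $s=\alpha/2$ and produces loops of lengths $\alpha$ and $\alpha+\beta$.

We claim that $\alpha\ge\beta$ at infinitely many splittings. A transverse measure on $\lambda_1$ gives positive masses $m_\alpha$, $m_\beta$ to the two loops. At the next splitting the masses are $m_\alpha-m_\beta$ for the shorter loop and $m_\beta$ for the longer one. If from some time on the shorter loop always became the large edge, its mass would decrease by the same positive amount at every step, which is impossible.

\subsection*{Two regular sequences}

First, let $\frac12\log p$ stay within a bounded distance of the splitting times. We always have
\[
\mathcal L(t)-\min_e\ell_e\le Z_1(t)\le\mathcal L(t),
\]
where the minimum is taken over the three edges. Indeed, we may give weight $1$ to the two longest edges; the remaining edge then has weight $0$ or $2$, and $2(1-\log2)>0$. At $t=t_p^\pm$ the shortest edge has length $O(\log\log p)$, by \eqref{three}. Hence $Z_1(t_p^\pm)\sim\log p$ and the sequence is regular. By \eqref{masses} and Theorem \ref{th1}(i), every weak limit $\mu$ along it satisfies $\mu(\lambda_1)=1/2$, and
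\[
E_p/(L^pw_p\log p)\to2 .
\]

Next, take the splittings with $\alpha\ge\beta$, and let $\frac12\log p$ stay within a bounded distance of the times $s=\alpha/4$ after them. By \eqref{three}, each edge then has length at least $(1/5-o(1))\mathcal L$ at $t=t_p^\pm$. No splitting occurs between $t_p^-$ and $t_p^+$, and the maximizing weights are bounded. So $Z_1(t_p^+)-Z_1(t_p^-)=O(\log\log p)$, and this sequence is regular too.

One of the three weights is the sum of the other two, so at least one of them differs from $1$ by $1/3$ or more. For such a weight, $\phi(1-\log\phi)\le0.95$. Therefore
\[
Z_1(t_p^+)\le(0.99+o(1))\log p .
\]
Along this sequence every weak limit satisfies
\[
\mu(\lambda_1)\le\frac{0.99}{1.99}<\frac12 ,
\]
and $\limsup E_p/(L^pw_p\log p)\le1.99$. The two sequences give different limits, and Theorem \ref{th3} follows. \hfill$\square$

\appendix
\section{Closed geodesics that follow the track}\label{app}

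The following estimate was used in the proof of Proposition \ref{lower}. Its point is that the loss in the length ratio is quadratic in the width of the track.

\begin{lem}\label{closed}
Let $t$ be large and $\delta=e^{-t}$, and let $c$ be a closed train path in $\tau_t$ with $m_e(c)\le2$ for all $e$. Then there is a closed geodesic $\gamma$ in $M$ whose length $\ell$ differs from that of $c$ by at most $C\delta$, with the following properties.

\medskip\noindent
(i) When $c$ and $\gamma$ are parametrized proportionally to arc length, $\gamma(s)$ is within $C\delta$ of the tie $c(s)$, and its direction is within $C\delta$ of the directions of the leaves through this tie.

\medskip\noindent
(ii) Every closed curve in $N$ homotopic to $f_0(\gamma)$ has length at least $L(1-C\delta^2)\ell$.
\end{lem}

\begin{proof}
Choose a leaf segment over each edge of $c$. Consecutive segments end on a common tie, and the direction field of $\lambda$ is Lipschitz. So the segments form a closed pseudo-orbit of the geodesic flow with at most $C$ jumps, each of size at most $C\delta$. The Anosov closing lemma provides $\gamma$ and proves (i).

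To prove (ii), we work in the universal covers. Let $z,z'$ be points of a lift of $\gamma$ with $1\le\dist(z,z')\le2$. By (i), both lie within $C\delta$ of one leaf. Let $q,q'$ be the points of this leaf at distance $1$ before the projection of $z$ and after the projection of $z'$. Then
\[
\dist(q,z)+\dist(z,z')+\dist(z',q')\le\dist(q,q')+C\delta^2 .
\]
The map $f_0$ is $L$-Lipschitz and multiplies $\dist(q,q')$ by $L$. It follows that
\begin{equation}\label{local}
\dist(f_0(z),f_0(z'))\ge L\dist(z,z')-C\delta^2 .
\end{equation}

Take points $z_0,z_1,\dots$ at unit spacing along the lift, and put $o_i=f_0(z_i)$. By \eqref{local}, the sides of the polygonal line $o_0o_1\dots$ have lengths between $L-C\delta^2$ and $L$, and its exterior angles are at most $C\delta$. Let $\omega$ be the angle between this line and the gradient of $\dist(o_0,\cdot)$. It vanishes on the first side and grows by at most $C\delta$ at each corner. Along a side it satisfies
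\[
\omega'=-\coth\bigl(\dist(o_0,\cdot)\bigr)\sin\omega\le-\sin\omega .
\]
Hence $\omega\le C\delta$ everywhere, and $\dist(o_0,o_i)\ge iL(1-C\delta^2)$ for all $i$. Letting $i\to\infty$, we see that the deck transformation of $N$ corresponding to $f_0(\gamma)$ has translation length at least $L(1-C\delta^2)\ell$.
\end{proof}

\end{document}
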